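# Chasing Nested Sets Without Convexity by Following the Maximum of a Gaussian Field

Claude

*Autonomous unpublished manuscript*

**Abstract**

The paper determines the randomized competitive ratio for chasing nested sets that are only assumed to be closed. In every complete separable metric space, the ratio for the worst starting point is equal, up to universal constants, to the doubling dimension. In particular, it is $\Theta(d)$ in every $d$-dimensional normed space, an order previously attained only for convex requests. The result follows from a characterization of the minimax movement inside a given set as the square of Talagrand's $\gamma_2$ functional of the square root of the metric. The algorithm is memoryless: it stays at the feasible point where a Gaussian field, drawn once, is largest. For tree and resistance metrics it attains the optimal leading constant. A deterministic algorithm is also given for request families of bounded complexity, including semialgebraic families. The results are applied to set-membership estimation with nonlinear parameterization.

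## 1. Introduction

Chasing problems are a basic model of online computation. A player in a metric space receives a sequence of sets, must enter each set before seeing the next one, and pays for the distance traveled. The model is a special case of metrical task systems [7] and contains the $k$-server problem. Friedman and Linial [19] asked for which families of sets, in which metric spaces, the player can stay within a constant factor of the offline optimum.

The question is well understood for convex sets. A finite ratio was obtained in [12], ratios linear in the dimension in [2,28], and a linear lower bound for every norm in [14]. Much of this progress came from the *nested* case, in which each request is contained in the previous one. This case was first solved in [3], with a ratio exponential in the dimension. The ratio was reduced to $O(d\log d)$ in [1] and, for the Euclidean norm, to $O(\sqrt{d\log d})$ in [11]; see also the recent preprint [13]. All these works use convexity in an essential way.

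Without convexity, the known bounds count points. The randomized ratio on $n$ points is $O(\log^2 n)$ [10], and this cannot be improved in general [9]. For requests with at most $w$ points there are a randomized ratio $O(w^2)$ [8] and a deterministic ratio $O(2^w)$ [15]. For nested requests on $n$ points, a uniformly random ranking gives $O(\log n)$, by the harmonic sum familiar from [24]. Papazov [27] examined whether a metric notion of dimension could replace the number of points. He showed that the doubling dimension does not control the deterministic ratio, even when the requests are balls. Nonconvex nested sets nevertheless arise naturally, for example as the sets of models consistent with a growing data record [21]. To our knowledge, no finite ratio was known for arbitrary nested requests, even in the plane.

Here we answer the question of Friedman and Linial for arbitrary nested closed sets and randomized algorithms. We show that:

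(i) The minimax expected movement inside a set $H$ of a metric space $(X,\rho)$ is of order $\gamma_2(H,\sqrt\rho)^2$.

(ii) The competitive ratio, for the worst starting point, is of the order of the doubling dimension. In a $d$-dimensional normed space it is $\Theta(d)$.

(iii) For tree and resistance metrics, the square root of the minimax movement equals the expected maximum of the Gaussian free field, up to an additive term of order $\sqrt{\operatorname{diam}H}$.

Randomization is necessary for (ii). It can be removed when the requests have bounded complexity:

(iv) If the requests come from a family whose incidences with balls have VC dimension $v$, there is a deterministic ratio $O(vD\log(2vD))$, where $D$ is the doubling dimension. This is optimal up to the logarithm. For semialgebraic requests the ratio is polynomial in the number of coefficients.

Several ingredients come from earlier work. The randomized algorithm is a perturbed leader in the sense of [22], and the Steiner point used in [11,28] is the mean of such a leader for a linear field. The functional in (i) is the one that Ding, Lee and Peres [17] found for cover times. Our adversary is a random walk, as in the cat-and-mouse game of [16], and its analysis uses a theorem of Lupu [23] and Zhai [31]. General metrics are reduced to trees by a theorem of Talagrand [29]; ultrametric subsets were used for online lower bounds in [4]. The recursion on smaller balls behind (iv) is related to that of [3].

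Section 2 formulates the problem and Section 3 describes the algorithms. The results are stated in Section 4 (Theorems 4.1–4.4 and Corollary 4.5) and applied to estimation in Section 5. All proofs are collected in Section 6, and Section 7 lists what remains open.

**Notation.**

* The letters $c,C$ denote positive universal constants whose values may change between occurrences. We write $A\asymp B$ when $cB\le A\le CB$; both sides may be infinite.
* The Euclidean norm and inner product are $|\cdot|$ and $\langle\cdot,\cdot\rangle$. For a finite set, $|F|$ is its cardinality. We put $s_+=\max(s,0)$.
* $B(x,r)$ is the closed ball and $\Delta(A)$ is the diameter of $A$, both for the metric $\rho$.
* The doubling constant $\lambda$ of $X$ is the least number such that every closed ball is covered by $\lambda$ closed balls of half the radius. The doubling dimension is $D=\log_2\lambda$. If $X$ has two points or more, then $D\in[1,\infty]$.

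## 2. Problem Formulation and Assumptions

The player starts at $x_0\in X$. At time $t=1,\dots,T$ it sees a set $K_t$ and chooses $x_t\in K_t$, without knowing $T$ or the later requests. We make two standing assumptions.

**(H1)** *The metric space $(X,\rho)$ is complete and separable and has at least two points.*

**(H2)** *The requests are nonempty closed sets with $K_1\supseteq\dots\supseteq K_T$. They are fixed independently of the random choices of the player.*

The offline optimum is $\operatorname{dist}(x_0,K_T)$. The randomized competitive ratio $R(x_0)$ is the infimum of the numbers $R$ for which some algorithm satisfies

$$\mathbb E\sum_{t=1}^T\rho(x_{t-1},x_t)\le R\,\operatorname{dist}(x_0,K_T)\tag{2.1}$$

on all request sequences. For a nonempty closed set $H\subseteq X$, the *minimax movement* is

$$V(H)=\inf_{\text{algorithms}}\ \sup_{H\supseteq K_1\supseteq\dots\supseteq K_T}\ \mathbb E\sum_{t=2}^T\rho(x_{t-1},x_t).\tag{2.2}$$

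It is nondecreasing in $H$. Requesting $\{x,y\}$ and then one of the two points shows that

$$V(H)\ge \Delta(H)/2.\tag{2.3}$$

Let $(F,u)$ be a finite metric space. A sequence $(\mathcal A_n)_{n\ge0}$ of successively finer partitions of $F$ is *admissible* if $\mathcal A_0=\{F\}$ and $|\mathcal A_n|\le2^{2^n}$. With $A_n(x)$ the cell of $\mathcal A_n$ that contains $x$, Talagrand's functional [30] is

$$\gamma_2(F,u)=\inf_{(\mathcal A_n)}\ \max_{x\in F}\sum_{n\ge0}2^{n/2}\operatorname{diam}_u A_n(x).$$

Since $\sqrt\rho$ is a metric, we may define

$$\Gamma(H)=\sup\left\{\gamma_2(F,\sqrt\rho)^2:\ F\subseteq H\text{ finite and nonempty}\right\}.\tag{2.4}$$

The next assumption is used only for deterministic algorithms.

**(H3)** *The requests belong to a known family $\mathcal F$ of closed sets with hitting dimension at most $v$, where $v\ge1$. That is, there are no $v+1$ closed balls such that every subcollection of them is exactly the collection of those met by some $K\in\mathcal F$.*

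Some restriction of this kind is needed. Request an $n\times n$ grid of spacing $1/n$ in the unit square, and then repeatedly remove the point occupied by the player. A deterministic player starting in the square travels at least $(n^2-1)/n$, while the offline optimum is at most $\sqrt2$. The same example shows that the independence in (H2) cannot be dropped.

## 3. The Gaussian Leader and a Deterministic Net Rule

The randomized algorithm consists of (3.2), (3.4) and (3.5) below. Consider first a finite set $F\subseteq X$. Choose vectors $a_x$, $x\in F$, in a Euclidean space such that

$$|a_x-a_y|^2\ge\rho(x,y)\quad\text{for all }x,y\in F.\tag{3.1}$$

Draw a standard Gaussian vector $g$ once and put $Z_x=\langle g,a_x\rangle$. The *Gaussian leader* answers the request $K\subseteq F$ with

$$\xi_K=\arg\max_{x\in K}Z_x.\tag{3.2}$$

The vectors are distinct, so the maximizer is almost surely unique. On a nested sequence, the leader moves only when its position becomes infeasible. Its cost will be expressed through

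$$m=\mathbb E\max_{x\in F}Z_x,\qquad \sigma=\max_{x,y\in F}|a_x-a_y|.\tag{3.3}$$

For a general metric, take an admissible sequence for $(F,\sqrt\rho)$ whose value is at most $2\gamma_2(F,\sqrt\rho)$. We may assume that it consists of singletons from some index on. With orthonormal vectors $e_{n,A}$, $A\in\mathcal A_n$, we use the finite sum

$$a_x=\sum_{n\ge1}\sqrt{\Delta(A_{n-1}(x))}\;e_{n,A_n(x)}.\tag{3.4}$$

If $n$ is the first index that separates $x$ from $y$, then $|a_x-a_y|^2\ge2\Delta(A_{n-1}(x))$. Hence (3.1) holds. On an infinite compact set, the selection $K\mapsto\xi_K$ is obtained as a limit over finite nets (Claim 4 in Section 6).

To compete with the offline optimum, put $\delta_t=\operatorname{dist}(x_0,K_t)$. The player stays at $x_0$ while $\delta_t=0$. Afterwards it plays

$$x_t=\xi^{(j)}_{K_t\cap B(x_0,2^j)},\qquad j=\lceil\log_2\delta_t\rceil,\tag{3.5}$$

where $\xi^{(j)}$ is the selection for the ball $B(x_0,2^j)$. The times with a common value of $j$ form *phase $j$*.

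The deterministic algorithm uses the same phases, assumes $D<\infty$ and has an integer parameter $k\ge1$. It relies on the $\varepsilon$-net theorem [6,20] in the following form. There is a universal $c_0\ge1$ such that, for a set system of VC dimension at most $v$ on a finite set $A$, some set of at most $c_0v$ points of $A$ meets every member with more than $|A|/2$ points.

In phase $j$, build an infinite tree of balls with root $B(x_0,2^j)$. The children of a ball of radius $r$ are at most $\lambda^k$ balls of radius $2^{-k}r$ that cover it, each of which meets it. A ball is *alive* if it meets the current request. Every living ball has a living child, and it keeps a pointer to one by working in rounds:

* At the start of a round, let $A$ be the set of its living children. Choose an ordered set $Q\subseteq A$ with $|Q|\le c_0v$ such that every $K\in\mathcal F$ meeting more than half of the balls in $A$ meets a ball in $Q$.
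* Point to the first living member of $Q$. When none is left, start a new round.

The pointers define an infinite branch from the root. The centers along this branch converge, and the limit lies in $K_t$ because all the balls are alive and $K_t$ is closed. The *net rule* plays this limit.

**Remark 3.1:** **(a)** The vectors in (3.1) represent $\sqrt\rho$, not $\rho$. For a finite subset of Euclidean space, equality in (3.1) is achieved by Lévy's Brownian motion. **(b)** The rule (3.5) depends only on the current request and on the initial random draw. **(c)** No claim is made about running time.

## 4. Statements of the Main Results

Assumptions (H1) and (H2) are in force throughout. We begin with the minimax movement.

**Theorem 4.1:** *For every nonempty closed set $H\subseteq X$,*

$$V(H)\asymp\Gamma(H).\tag{4.1}$$

*If $\Gamma(H)<\infty$, then $H$ is compact and the upper bound is attained by a memoryless rule $x_t=\xi_{K_t}$.*

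The competitive ratio is obtained by applying (4.1) to balls.

**Theorem 4.2:** *For every $x_0\in X$,*

$$R(x_0)\asymp\sup_{r>0}\frac{\Gamma(B(x_0,r))}{r},\tag{4.2}$$

*and the upper bound is attained by (3.5). Moreover,*

$$\sup_{x_0\in X}R(x_0)\asymp D.\tag{4.3}$$

**Remarks on Theorem 4.2:** **(a)** Nested closed sets can be chased with a ratio bounded uniformly in the starting point if and only if the space is doubling. **(b)** Nestedness is essential. On every $n$-point space, requests that omit a single point force a ratio $\Omega(\log n)$ [9]. **(c)** For convex requests in a finite-dimensional normed space, the mean $\mathbb Ex_t$ is feasible and moves no more than $x_t$ does in expectation. This recovers the known deterministic order $O(d)$ of [28] in the nested case, with convexity used only to remove the randomness.

We say that $\rho$ is a *resistance metric* on a finite set $F$ if it is the restriction to $F$ of the effective resistance of a finite connected electrical network. Tree metrics are examples. The Gaussian free field of the network then gives equality in (3.1).

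**Theorem 4.3:** *Let $F\subseteq X$ be finite. Under (3.1), the expected movement of the Gaussian leader on every nested sequence in $F$ is at most $(m+2\sigma)^2$. If $\rho$ is a resistance metric on $F$ and equality holds in (3.1), then $\sigma^2=\Delta(F)$ and*

$$m^2-2\sigma^2\le V(F)\le(m+2\sigma)^2.\tag{4.4}$$

Thus $V(F)=(1+o(1))m^2$ on resistance metrics when $\sigma=o(m)$.

The square in (4.4) means that the costs of different scales do not simply add. Let $F$ be the set of leaves of a tree of depth $k$ in which each vertex at depth $j-1$ has $2^{4^j}$ children, joined to it by edges of length $4^{-j}$. Any one level, taken alone, costs order $1$. A greedy descent gives $m\ge ck$, and maximizing separately over the edges of each level gives $m\le Ck$. Hence $V(F)\asymp k^2$. The random ranking bound $\Delta(F)\log|F|$ is of order $4^k$ here.

The next theorem concerns deterministic algorithms. It therefore also covers requests that react to the player.

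**Theorem 4.4:** *Suppose that $D<\infty$ and that (H3) holds. For a suitable $k$, the net rule has competitive ratio at most $CvD\log(2vD)$ from every starting point. Conversely, for all integers $v\ge1$ and $h\ge\max(1,\log_2v)$, there are a space with $D=h+\log_2v$ and a family of hitting dimension at most $2v$ for which every deterministic algorithm has ratio at least $vD/2$.*

For normed spaces the results take the following form.

**Corollary 4.5:** **(a)** *In every normed space of dimension $d\ge1$, we have $R(x_0)\asymp d$ for all $x_0$.*

**(b)** *Fix integers $s,q\ge1$ and a formula that combines $s$ inequalities $P_i(x)\ge0$ by "and" and "or". Let $\mathcal F$ consist of the nonempty subsets of Euclidean $\mathbb R^d$ that it defines when the $P_i$ range over polynomials of degree at most $q$. Put $p=s\binom{d+q}{d}$. Nested requests from $\mathcal F$ can be chased deterministically with ratio at most $Cp\,d^2\log^2(2p)$. For the conjunction of two inequalities and $4\le q<d$, every deterministic algorithm starting at $0$ has ratio at least $\left(\binom dq-1\right)\sqrt{2/q}$.*

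For two inequalities of fixed degree $q\ge4$, the deterministic ratio is therefore between $d^q$ and $d^{q+2}\log^2d$, up to factors depending on $q$. The randomized ratio is $O(d)$ for every degree.

## 5. Set-Membership Estimation with Nonlinear Parameterization

Let $\theta$ be an unknown vector in a $d$-dimensional normed space, observed through

$$y_t=f_t(\theta)+e_t,\qquad|e_t|\le\varepsilon_t,\qquad t=1,2,\dots\tag{5.1}$$

The bounds $\varepsilon_t$ and the real functions $f_t$ are known, and each $f_t$ is $L$-Lipschitz. An example is frequency estimation, where $f_t(\theta)=\cos\langle\theta,\varphi_t\rangle$ with bounded $\varphi_t$. We assume that the data do not depend on the random choices of the estimator. This excludes closed-loop operation in which the estimate drives the input.

The consistent sets

$$K_t=\{\vartheta:\ |y_i-f_i(\vartheta)|\le\varepsilon_i\ \text{ for all } i\le t\}$$

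are closed and nested, and they contain $\theta$. For linear $f_t$ they are convex, which is the basis of the reduction to convex body chasing in [21]. In general they may have arbitrarily many components.

Let $\hat\theta_t\in K_t$ be given by (3.5), starting from $\hat\theta_0$. Corollary 4.5(a) and monotone convergence yield

$$\mathbb E\sum_{t\ge1}\|\hat\theta_t-\hat\theta_{t-1}\|\le Cd\,\|\theta-\hat\theta_0\|.\tag{5.2}$$

Hence $\hat\theta_t$ converges almost surely, and its limit is consistent with the entire data record. No excitation or identifiability condition is needed, and the limit need not be $\theta$. Since $|y_t-f_t(\hat\theta_t)|\le\varepsilon_t$, we also obtain

$$\mathbb E\sum_{t\ge1}\left(|y_t-f_t(\hat\theta_{t-1})|-\varepsilon_t\right)_+\le CLd\,\|\theta-\hat\theta_0\|.\tag{5.3}$$

Every nested sequence of closed sets arises from (5.1), by taking $f_t=\operatorname{dist}(\cdot,K_t)$ and $y_t=\varepsilon_t=0$. So the factor $d$ in (5.2) is optimal among estimators that remain consistent with the data. By the grid example of Section 2, no deterministic estimator of this kind satisfies (5.2) with any finite constant when $d=2$.

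## 6. Proofs of Results

Besides the $\varepsilon$-net theorem and two facts of real algebraic geometry, stated where they are needed, we use the following results.

**(F1)** For a standard Gaussian vector $g$, a vector $a$ and a Lipschitz function $h$, we have $\mathbb E[\langle g,a\rangle h(g)]=\mathbb E\langle a,\nabla h(g)\rangle$ and $\operatorname{Var}h(g)\le\mathbb E|\nabla h(g)|^2$. These are Gaussian integration by parts and the Gaussian Poincaré inequality.

**(F2)** (Talagrand [29,30]; see also [25, Section 1.1.1].) A centered Gaussian process on a finite set $F$ with $\mathbb E(Z_x-Z_y)^2=u(x,y)^2$ satisfies $\mathbb E\max Z_x\ge c\gamma_2(F,u)$. Moreover, every finite metric space $(F,u_0)$ has a subset $S$ carrying an ultrametric $u$ with $u\le u_0\le Cu$ on $S$ and $\gamma_2(S,u)\ge c\gamma_2(F,u_0)$.

**(F3)** ([31, Theorem 3.1], a variant of a theorem in [23].) Consider a finite connected network with conductances $\kappa_{wy}$, and put $\kappa_w=\sum_y\kappa_{wy}$. Let $W$ be the random walk started at $o$ with unit exponential holding times and jump probabilities $\kappa_{wy}/\kappa_w$. Put

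$$L_t(x)=\frac1{\kappa_x}\int_0^t\mathbf 1\{W_s=x\}\,ds,\qquad\tau^+(s)=\inf\{t:L_t(o)\ge s\}.$$

Let $\eta$ be the centered Gaussian field with $\eta_o=0$ and $\mathbb E(\eta_x-\eta_y)^2=R_{\rm eff}(x,y)$. For every $s>0$, the vector $\big(\sqrt{2L_{\tau^+(s)}(x)}\big)_x$ is stochastically dominated by $\big((\eta_x+\sqrt{2s})_+\big)_x$.

We also need an elementary bound. If $H$ contains $N\ge2$ points at mutual distances at least $\varepsilon$, then

$$\Gamma(H)\ge\tfrac12\,\varepsilon\log_2N.\tag{6.1}$$

Indeed, let $n$ be the last index at which admissibility forces fewer than $N$ cells. Some cell of $\mathcal A_n$ contains two of the points, and $2^{n+1}\ge\log_2N$.

**Proof of Theorem 4.1:** The first three claims concern a finite set $F$ with at least two points and vectors satisfying (3.1). For nonempty $K\subseteq F$, put

$$M_K=\max_{x\in K}Z_x,\qquad\Phi(K)=\mathbb E\left[M_K^2-|a_{\xi_K}|^2\right].$$

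The function $M_K$ is Lipschitz in $g$, with gradient $a_{\xi_K}$ almost everywhere. The potential $\Phi$ vanishes on singletons. We first compute the cost of removing one point.

**Claim 1:** *If $x\in K$ and $K'=K\setminus\{x\}$ is nonempty, then*

$$\mathbb E|a_{\xi_K}-a_{\xi_{K'}}|^2=\Phi(K)-\Phi(K')+\mathbb E(M_K-M_{K'})^2.\tag{6.2}$$

**Proof of Claim 1:** Let $h=M_K-M_{K'}=(Z_x-M_{K'})_+$. Its gradient is $\mathbf 1\{Z_x>M_{K'}\}(a_x-a_{\xi_{K'}})$ almost everywhere. On the event $Z_x>M_{K'}$ we have $M_K=Z_x$ and $\xi_K=x$. Outside it, $h=0$ and almost surely $\xi_K=\xi_{K'}$. Therefore (F1) gives

$$\mathbb E[M_K(M_K-M_{K'})]=\mathbb E[Z_xh]=\mathbb E\langle a_x,\nabla h\rangle=\mathbb E\langle a_{\xi_K},a_{\xi_K}-a_{\xi_{K'}}\rangle.$$

Apply the identity $2\langle a,a-b\rangle=|a-b|^2+|a|^2-|b|^2$ to the first and last expressions. This gives (6.2). ◁

**Claim 2:** *For all nonempty sets $F\supseteq K_1\supseteq\dots\supseteq K_T$,*

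$$\mathbb E\sum_{t=2}^T\rho(\xi_{K_{t-1}},\xi_{K_t})\le(m+2\sigma)^2.$$

**Proof of Claim 2:** Translating all the vectors changes neither the leader nor $m$ nor $\sigma$. We may thus assume that one of them is zero, so that $|a_x|\le\sigma$ for all $x$.

Deleting repeated requests does not change the movement. Inserting further requests cannot decrease it, by the triangle inequality for $\rho$. We may therefore assume that $K_1=F$, that each step removes one point, and that $K_T$ is a singleton. Write $M_t=M_{K_t}$. By (3.1) and Claim 1, the expected movement is at most

$$\Phi(F)+\mathbb E\sum_{t=1}^{T-1}(M_t-M_{t+1})^2.\tag{6.3}$$

By (F1), $\Phi(F)\le m^2+\operatorname{Var}M_F\le m^2+\sigma^2$.

The means $m_t=\mathbb EM_t$ decrease from $m$ to $0$. If $x$ is removed at step $t$ and $y$ remains, then $m_t-m_{t+1}\le\mathbb E|Z_x-Z_y|\le\sigma$. Put $t_0=1$. As long as $t_i<T$, let $t_{i+1}$ be the largest $t\le T$ with $m_{t_i}-m_t\le2\sigma$. Then $t_{i+1}>t_i$. Every block $[t_i,t_{i+1}]$ except possibly the last lowers the mean by more than $\sigma$, so there are at most $m/\sigma+1$ blocks.

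The differences $M_t-M_{t+1}$ are nonnegative. Hence the contribution of one block to the sum in (6.3) is at most

$$\mathbb E(M_{t_i}-M_{t_{i+1}})^2\le(m_{t_i}-m_{t_{i+1}})^2+\sigma^2\le2\sigma(m_{t_i}-m_{t_{i+1}})+\sigma^2.$$

Here we used (F1) and the fact that the gradient of $M_{t_i}-M_{t_{i+1}}$ has norm at most $\sigma$. Summing over the blocks gives at most $3\sigma m+\sigma^2$. Thus (6.3) is at most $m^2+3\sigma m+2\sigma^2\le(m+2\sigma)^2$. ◁

**Claim 3:** *The vectors (3.4) satisfy $m+2\sigma\le C\gamma_2(F,\sqrt\rho)$.*

**Proof of Claim 3:** Write $\gamma=\gamma_2(F,\sqrt\rho)$. We have $|a_x|\le\sum_n\sqrt{\Delta(A_n(x))}\le2\gamma$, so $\sigma\le4\gamma$. Let $G$ be the maximum of $2^{-n/2}|\langle g,e_{n,A}\rangle|$ over the indices occurring in (3.4). For $s\ge2$, a union bound gives

$$\mathbb P(G>s)\le2\sum_{n\ge1}2^{2^n}e^{-2^{n-1}s^2}\le2\sum_{n\ge1}e^{-2^{n-2}s^2}.$$

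Hence $\mathbb EG\le C$. Finally, for every $x$,

$$Z_x\le G\sum_{n\ge1}2^{n/2}\sqrt{\Delta(A_{n-1}(x))}\le2\sqrt2\,\gamma\,G.$$

Taking the maximum over $x$ and then the expectation proves the claim. ◁

The following claim removes the restriction to finite sets and completes the upper bound.

**Claim 4:** *If $\Gamma(H)<\infty$, then $H$ is compact. Moreover, there are random points $\xi_K\in K$, indexed by the nonempty closed sets $K\subseteq H$, whose expected movement along every nested sequence is at most $C\Gamma(H)$.*

**Proof of Claim 4:** By (6.1), $H$ is totally bounded, and hence compact by (H1). Let $\mathcal K$ be the collection of its nonempty closed subsets, and let $F_n\subseteq H$ be a finite $1/n$-net. For $K\in\mathcal K$, the set

$$K^n=\{y\in F_n:\operatorname{dist}(y,K)\le1/n\}$$

is nonempty and increases with $K$. Let $\mu_n$ be the joint law of the leaders of the sets $K^n$, $K\in\mathcal K$, for the vectors (3.4) on $F_n$. It is a finitely supported probability measure on the compact Hausdorff space $H^{\mathcal K}$.

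By weak-* compactness, a subnet of $(\mu_n)$ converges to a Radon probability measure $\mu$. Let $(\xi_K)_{K\in\mathcal K}$ be the coordinates under $\mu$. The continuous function $\operatorname{dist}(\xi_K,K)$ has $\mu_n$-integral at most $1/n$. Hence $\xi_K\in K$ almost surely under $\mu$, and we redefine $\xi_K$ to be a fixed point of $K$ on the exceptional set.

The movement along a fixed nested sequence is also a continuous function on $H^{\mathcal K}$. Its $\mu_n$-integral is at most $C\Gamma(H)$ by Claims 2 and 3, so the same holds for $\mu$. ◁

We turn to the lower bound, beginning with resistance metrics.

**Claim 5:** *Let $\rho$ be a resistance metric on a finite set $F$, and suppose that equality holds in (3.1). Then $V(F)\ge m^2-2\Delta(F)$.*

**Proof of Claim 5:** We may assume $N=|F|\ge2$. Fix $o\in F$ and run the walk of (F3) on the network, independently of the player. Put $\tau_0=0$. Let $\tau_1<\dots<\tau_{N-1}$ be the successive times at which the walk first visits a new point of $F$. For $i=1,\dots,N-1$, request the set $K_i$ of points of $F$ not visited by time $\tau_{i-1}$. The answer $x_i$ depends only on the player's randomness and on the walk up to $\tau_{i-1}$. The walk avoids $x_i$ during $[\tau_{i-1},\tau_i)$.

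For a vertex $w$ and a point $x\in F$, put

$$\Psi(w,x)=R_{\rm eff}(o,w)-R_{\rm eff}(w,x).$$

Effective resistance is a metric, so

$$|\Psi(w,x)|\le\Delta(F),\qquad|\Psi(w,x)-\Psi(w,y)|\le\rho(x,y).\tag{6.4}$$

The function $w\mapsto\frac12\left(\Psi(w,x)+R_{\rm eff}(o,x)\right)$ is the voltage of a unit current from $x$ to the grounded vertex $o$. Consequently,

$$\sum_y\kappa_{wy}\left(\Psi(y,x)-\Psi(w,x)\right)=2\cdot\mathbf 1\{w=o\}-2\cdot\mathbf 1\{w=x\},$$

and $\Psi(W_t,x)-2L_t(o)+2L_t(x)$ is a martingale. The times $\tau_i$ are integrable. The strong Markov property and optional stopping give

$$2\,\mathbb E\left[L_{\tau_i}(o)-L_{\tau_{i-1}}(o)\right]=\mathbb E\left[\Psi(W_{\tau_i},x_i)-\Psi(W_{\tau_{i-1}},x_i)\right].$$

We sum over $i$, group the two terms evaluated at each intermediate $W_{\tau_i}$, and use (6.4):

$$2\,\mathbb EL_{\tau_{N-1}}(o)\le2\Delta(F)+\mathbb E\sum_{i=2}^{N-1}\rho(x_{i-1},x_i).\tag{6.5}$$

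It remains to bound the left side. Let $M=\max_{x\in F}\eta_x\ge0$, so that $\mathbb EM=m$. If $L_{\tau^+(s)}(x)=0$ for some $x\in F$, then $\tau_{N-1}\ge\tau^+(s)$, and so $L_{\tau_{N-1}}(o)\ge s$. By (F3) and the symmetry of $\eta$,

$$\mathbb P\left(L_{\tau_{N-1}}(o)\ge s\right)\ge\mathbb P\left(\min_{x\in F}\eta_x\le-\sqrt{2s}\right)=\mathbb P(M^2\ge2s).$$

Integrating in $s$ gives $2\,\mathbb EL_{\tau_{N-1}}(o)\ge\mathbb EM^2\ge m^2$. By (6.5), the player's movement, averaged over the walk and its own randomness, is at least $m^2-2\Delta(F)$. Only finitely many request sequences occur, so one fixed sequence forces at least this expected movement. ◁

Now let $F\subseteq H$ be finite with at least two points. Apply (F2) to $(F,\sqrt\rho)$. We obtain a subset $S$ and an ultrametric $u$ with $u^2\le\rho$ on $S$ and $\gamma_2(S,u)\ge c\gamma_2(F,\sqrt\rho)$.

The function $u^2$ is also an ultrametric. It is therefore the distance between the leaves of a weighted tree, and thus a resistance metric. Let $m$ be the expected maximum over $S$ of the corresponding Gaussian free field. Passing from $\rho$ to $u^2$ can only decrease the movement, so Claim 5 and (2.3) give

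$$V(H)\ge m^2-2\Delta(S)\ge m^2-4V(H)$$

whenever $V(H)<\infty$. Hence $V(H)\ge m^2/5$. By (F2), $m\ge c\gamma_2(S,u)$, and so $V(H)\ge c\gamma_2(F,\sqrt\rho)^2$. Taking the supremum over $F$ proves (4.1). ◁

**Proof of Theorem 4.2:** Let $G$ denote the supremum in (4.2). Since $\Gamma(\{x_0,y\})=\rho(x_0,y)$, we have $G\ge1$.

For requests inside $B(x_0,r)$, the offline optimum is at most $r$. Hence $V(B(x_0,r))\le rR(x_0)$, and Theorem 4.1 gives $R(x_0)\ge cG$.

Suppose next that $G<\infty$. All closed balls around $x_0$ are then compact, so the distance $\delta_t$ is attained and the intersection in (3.5) is nonempty. The numbers $\delta_t$ are nondecreasing, and the phases are deterministic time intervals. Entering phase $j$ costs at most $2\cdot2^j$. By Claim 4, the expected movement within the phase is at most $CG2^j$. The last phase $J$ satisfies $2^J<2\delta_T$. The total expected cost is therefore at most

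$$\sum_{j\le J}(CG+2)2^j\le4(CG+2)\,\delta_T,$$

which proves (4.2).

For the lower bound in (4.3), let $N$ be an integer with $2\le N\le\lambda$. Some ball $B(x,r)$ cannot be covered by $N-1$ balls of radius $r/2$. Choosing points greedily, we find in it $N$ points at mutual distances greater than $r/2$. By (6.1), $\Gamma(B(x,r))/r\ge\frac14\log_2N$.

For the upper bound, assume $D<\infty$ and let $F\subseteq B(x,r)$ be finite. For $n\ge1$, put $k_n=\lfloor2^{n-1}/D\rfloor$. The set $F$ can be partitioned into at most $\lambda^{k_n}\le2^{2^{n-1}}$ cells of diameter at most $2^{1-k_n}r$. The common refinements of the first $n$ of these partitions form an admissible sequence. Therefore

$$\gamma_2(F,\sqrt\rho)\le2\sqrt r\sum_{n\ge0}2^{n/2}\,2^{-2^{n-2}/D}\le C\sqrt{rD},$$

where the last step follows by splitting the sum at $2^n=D$. Hence $\Gamma(B(x,r))\le CrD$, and (4.3) follows from (4.2). ◁

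**Proof of Theorem 4.3:** The case $|F|=1$ is trivial. Otherwise, the upper bounds are Claim 2 and the lower bound is Claim 5. ◁

**Proof of Theorem 4.4:** Closed balls in a complete doubling space are compact, so the root is alive throughout its phase. By (H3), the sets $Q$ required by the net rule exist. They are nonempty, because the current request meets every ball in $A$.

When a round ends, the current request meets no ball of $Q$, and hence at most half of the balls of $A$. Since the requests are nested, dead balls stay dead. Each ball therefore has at most $1+kD$ rounds. Its pointer takes at most

$$P=c_0v(1+kD)$$

values and changes at most $P$ times. Choose $k=\max\left(4,\lceil2\log_2(4c_0vD)\rceil\right)$. Then $2^k/k\ge2^{k/2}\ge4c_0vD$. Consequently $P2^{-k}\le\frac12$ and $P\le CvD\log(2vD)$.

The center of a child of a ball of radius $r$ is within $(1+2^{-k})r$ of the center of that ball. Hence the limit of every branch through the ball is within $3r$ of its center.

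Within phase $j$, charge each move to the first ball on the branch whose pointer changed. If this ball has depth $i$, the move has length at most $6\cdot2^j2^{-ki}$. At most $P^i$ balls of depth $i$ ever lie on the branch, and each is charged at most $P$ times. The movement within the phase is thus at most

$$6\cdot2^j\sum_{i\ge0}P^{i+1}2^{-ki}\le12P\,2^j.$$

Entering the phase costs at most $6\cdot2^j$. Summing over the phases as before gives the ratio $4(12P+6)$.

For the converse, take $v$ blocks of $2^h$ points each, with all distances equal to $1$. Then $D=h+\log_2v$. Let $\mathcal F$ consist of the nonempty unions of at most one dyadic interval from each block. The closed balls are the singletons and the whole space, and the latter is met by every request. Two dyadic intervals are disjoint or nested, so three points of one block cannot be shattered. The hitting dimension is therefore at most $2v$.

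The adversary first requests the whole space. It then replaces the interval containing the player by the half that does not contain the player, or deletes that interval if it is a singleton. It stops when one point remains. This forces $v(h+1)-1\ge vh\ge vD/2$ moves, while the offline optimum is at most $1$. ◁

**Proof of Corollary 4.5:** Comparing volumes gives $2^d\le\lambda\le5^d$, and $R(x_0)$ is invariant under translations. Part (a) follows from (4.3).

For (b), we bound the hitting dimension by a standard counting argument; see [18,26] for related VC bounds for quantified formulas. We use two facts from [5].

* *Block elimination* [5, Section 14.1]. Given $s'$ polynomials of degree at most $q'\ge2$ in $(x,b)\in\mathbb R^d\times\mathbb R^p$, there are at most $(s'q')^{Cd}$ polynomials in $b$, of degree at most $(q')^{Cd}$, with the following property. The set of sign vectors that the original polynomials take as $x$ varies is constant on each connected component of each sign condition of the new polynomials.
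* *Counting components* [5, Chapter 7]. The sign conditions of $N$ polynomials of degree at most $\Lambda$ on $\mathbb R^p$ have at most $(CN\Lambda)^p$ connected components in total.

Let $b\in\mathbb R^p$ list the coefficients of $P_1,\dots,P_s$. For a ball $B(z,r)$, apply block elimination to these polynomials together with $r^2-|x-z|^2$. The number and the degrees of the resulting polynomials are at most $\Lambda=(2sq)^{Cd}$. Whether the request with coefficients $b$ meets the ball is constant on each of the resulting components.

Thus $n$ balls admit at most $(Cn\Lambda^2)^p$ incidence patterns. If they are shattered, then $2^n\le(Cn\Lambda^2)^p$. This gives $n\le Cp\log(2p\Lambda)\le Cpd\log(2p)$, because $s,q\le p$. Since $D\le3d$ and $d\le p$, Theorem 4.4 yields the stated ratio.

For the lower bound, let $F$ be the set of vectors in $\{0,1\}^d$ with exactly $q$ ones. For $a\in F$, write $x^a=\prod_{i:a_i=1}x_i$. For every $E\subseteq F$, the set $F\setminus E$ is defined by the two inequalities

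$$\sum_i(x_i^2-x_i)^2+\Big(\sum_ix_i-q\Big)^2\le0,\qquad\sum_{a\in E}x^a\le0,$$

both of degree at most $q$. The adversary requests $F$ and then repeatedly removes the player's position until one point remains. This forces $\binom dq-1$ moves, each of length at least $\sqrt2$. The offline optimum is $\sqrt q$. ◁

## 7. Concluding Remarks

Nested requests need no geometric structure in order to be chased by a randomized player. The cost is governed by the ambient metric alone: by $\gamma_2(\cdot,\sqrt\rho)^2$ on a given set, and by the doubling dimension in the worst case. Three questions are left unanswered:

(i) whether the leading constant in (4.4) is also correct for other metrics that admit equality in (3.1), in particular the Euclidean metric;

(ii) whether the logarithm in Theorem 4.4 is necessary; and

(iii) for which nonconvex families the order $\Theta(d)$ can be reached in polynomial time.

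The question of Friedman and Linial for sequences that are not nested is not addressed by these results.
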